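# Large Deviations and Real Moments of Character Sums: Asymptotics and Short Approximations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r$ be prime, and let $x\to\infty$ with $x=r^{o(1)}$. We find the asymptotic proportion of Dirichlet characters modulo $r$ for which $|\sum_{n\le x}\chi(n)|$ exceeds $\sqrt x$ times a given positive power of $\log x$. We deduce an asymptotic formula for the $2q$-th moment for every real $q>1$. Both results are unconditional and also hold for zeta sums. The proof combines a trimmed spine decomposition of a random Euler product with a linear operator that replaces noise-stable functions by short polynomials.

## 1 Introduction

The character sums $\sum_{n\le x}\chi(n)$ modulo a prime $r$ have mean square about $x$, while their higher moments are governed by rare characters. If $q$ is an integer and $x^q<r$, orthogonality turns the $2q$-th moment into a counting problem. Harper, Nikeghbali and Radziwiłł [11], and independently Heap and Lindqvist [12], showed that the count is asymptotic to $C_qx^q(\log x)^{(q-1)^2}$. Conjecture 1 of [11] predicts the same shape for all real $q\ge1$ in the Steinhaus random model. For non-integer $q$ there is no power to expand, so orthogonality does not directly connect characters to that model.

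This paper proves the real-exponent formula for the character sums themselves, for all lengths $x=r^{o(1)}$. The contributions are as follows.

- **Exact large deviations.** We obtain the proportion of characters with a large sum, including its polynomial prefactor and leading constant (Theorem 1).
- **All real moments above the second.** We obtain the asymptotic formula for every real $q>1$ (Theorem 2).
- **Transfer by short approximation.** We show that these statistics agree in all families that are orthogonal up to a large power of $x$ (Section 3). No information about zeros of $L$-functions is used beyond the prime number theorem.

We place the results in three contexts.

**Number theory context.** Granville and Soundararajan [6] compared characters with the random model through integer moments. In the model, Harper [8] found the order of magnitude of all real moments with $q\ge1$. Gorodetsky and Wong [5] found asymptotics for $q<1$. For characters, low moments are bounded in [9, 10]. Szabó proved upper bounds of the expected order for real $q>2$ under the generalized Riemann hypothesis [17], and matching unconditional lower bounds [18]. The recent preprint [19] treats moments of orders 2 to 4 by comparison with the model, using Harper's order-of-magnitude estimate. Some of these results allow longer sums than ours. To our knowledge, no asymptotic formula was known for any non-integer $q>1$ when $r$ is as small as $x^{\omega(x)}$, with $\omega(x)\to\infty$ arbitrarily slowly. The same is true of the tail probabilities.

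**Probabilistic method.** Our starting point is the work of Blanchet, Cai, Mohanty and Zhang [2] on first passage times of branching random walks. They tilt one line of descent, the spine [13], and discard the branches that leave it early. The resulting bias is small relative to the rare probability. We use this scheme for the branching structure of an Euler product. Our way of selecting the spine resembles the formula of Dieker and Yakir [3]. Assiotis and Najnudel [1] solved a related real-moment problem for random matrices. The reduction to Euler product integrals follows Harper [8].

**Approximation theory.** The analytic input to the transfer adapts the holomorphic semigroup arguments of Pisier [15], Mendel and Naor [14], and Eskenazis and Ivanisvili [4]. Allowing higher degrees for smaller primes is a device familiar from [7].

Section 2 states the results and carries out the model computations. These identify the constant and supply a weighted bound. Section 3 passes from the model to arithmetic families, which is the main step. Section 4 concludes, and Appendix A contains three deferred proofs.

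**Notation.** We write $L=\log x$. The letter $p$ denotes a prime, $P(n)$ is the largest prime factor of $n$, and $d_j$ is the $j$-fold divisor function. Fix a compact interval $\mathcal Q\subset(1,\infty)$ containing $q$ in its interior, and an integer $m\ge\max\mathcal Q+1$. Implied constants depend on $\mathcal Q$, on $m$ and on any displayed subscripts. Throughout, $x$ is large. Put
$$\|Y\|_{s,\infty}=\sup_{\lambda>0}\lambda\,\mathbb P(|Y|>\lambda)^{1/s},\qquad \|Y\|_*=\|Y\|_{2q,\infty},\qquad \mathcal N=\Big(\frac{L^{(q-1)^2}}{\sqrt{\log L}}\Big)^{1/2q}.$$

We use two standard facts. First, for $s>1$, $\|Y\|_{s,\infty}$ is equivalent to the norm $\sup_E\mathbb P(E)^{1/s-1}\mathbb E[|Y|\mathbf 1_E]$. The triangle inequality therefore holds for arbitrary sums, up to one constant. Second, by Marcinkiewicz interpolation, a linear operator of norm at most $c$ on both $L^2$ and $L^{2m}$ has norm $\ll c$ for $\|\cdot\|_*$.

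## 2 Large deviations for character sums

### 2.1 Setup and main results

Let $h$ be a random completely multiplicative function on the integers with $P(n)\le x$, satisfying $|h(p)|=1$. Call $h$ **$H$-orthogonal** if
$$\mathbb E[h(a)\overline{h(b)}]=\mathbf 1_{a=b}\qquad\text{for all such }a,b\le H.$$
The Steinhaus function $f$, whose values $f(p)$ are independent and uniform on the unit circle, is $H$-orthogonal for every $H$. Write
$$X(h)=x^{-1/2}\sum_{n\le x}h(n),\qquad X=X(f).$$

To define the constant, let $W$ be a complex Brownian motion with $\mathbb E|W(v)|^2=v$. For $\theta\ge2$ set
$$\mathcal R(u)=\exp\int_0^1(e^{-iuv}-1)\Big(\frac{q\,dv}{v}+\frac{dW(v)}{\sqrt v}\Big),\qquad \mathcal G(u)=\exp\int_1^\theta e^{-iuv}\frac{dW(v)}{\sqrt v},$$
$$\mathcal B^K=\int_{-K}^K|\mathcal R(u)|^2du,\qquad \mathcal Y^K=\frac1{2\pi}\int_{-K}^K\mathcal R(u)(\mathcal G(u)-1)e^{i\theta u}du .$$
We shall show that these converge in probability as $K\to\infty$, to finite limits $\mathcal B$ and $\mathcal Y_\theta$. Define
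$$C_q=a(q)\frac{\Gamma(2q-1)}{\Gamma(q)^2}\lim_{\theta\to\infty}\frac{2\pi e^{\gamma q^2}}{\theta^{(q-1)^2}}\,\mathbb E\frac{|\mathcal Y_\theta|^{2q}}{\mathcal B},\tag{1}$$
where $\gamma$ is Euler's constant and $a(q)=\prod_p(1-1/p)^{q^2}\,\mathbb E|1-f(p)p^{-1/2}|^{-2q}$.

**Theorem 1 (large deviations).** *Fix $q>1$. The limit in (1) exists, and $0<C_q<\infty$. Let $x\to\infty$, and let $h$ be $H$-orthogonal with $\log H/\log x\to\infty$. Then, uniformly in $z\in\mathbb R$,*
$$\mathbb P\big(|X(h)|>L^{q-1}e^z\big)=\frac{L^{1-q^2}e^{-2qz}}{2q\sqrt{\pi\log L}}\Big(C_q\,e^{-z^2/\log L}+o(1)\Big).$$

**Theorem 2 (moments).** *Under the same assumptions, $\mathbb E|X(h)|^{2q}\sim C_qL^{(q-1)^2}$.*

**Example 3 (characters).** A uniformly chosen character modulo a prime $r>x$ is $(r-1)$-orthogonal. Hence, if $x\to\infty$ and $x=r^{o(1)}$, then for all fixed real $q>1$ and $b>0$,
$$\frac1{r-1}\sum_{\chi\ne\chi_0}\Big|\sum_{n\le x}\chi(n)\Big|^{2q}\sim C_q\,x^q(\log x)^{(q-1)^2},$$
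$$\frac{\#\{\chi:|\sum_{n\le x}\chi(n)|>\sqrt x(\log x)^b\}}{r-1}\sim\frac{C_{1+b}\,(\log x)^{-b^2-2b}}{2(1+b)\sqrt{\pi\log\log x}}.$$
The principal character is negligible in both formulas. Equivalently, for each $\eta>0$ there are $c>0$ and $x_0$ such that both hold with relative error at most $\eta$ when $x_0\le x\le r^c$. The same is true after twisting by any fixed unimodular completely multiplicative function.

**Example 4 (zeta sums).** Both formulas also hold for $\sum_{n\le x}n^{it}$, with $t$ uniform in $[r,2r]$. Indeed, let $k\ge0$ be integrable with compactly supported Fourier transform. If $t$ has density proportional to $k(t/r)$, then $n^{it}$ is $\sqrt r$-orthogonal for large $r$. Take Beurling–Selberg functions $k_-\le\mathbf 1_{[1,2]}\le k_+$ with $\int(k_+-k_-)$ arbitrarily small, and apply the theorems to $k_+$ and to $k_+-k_-$.

### 2.2 The spine and the nature of the "most likely character"

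This subsection is motivation only. By Mellin inversion, $X$ is an integral of an Euler product $F(t)$ along the critical line. Its values at frequencies a distance $1/\ell$ apart share the primes with $\log p\le\ell$. Thus $\log|F|$ resembles a branching random walk with $\log L$ generations and $L$ leaves.

A sum of size $L^{q-1}$ comes from one leaf at which $|F|\approx L^q$. This suggests probability about $L\cdot L^{-q^2}/\sqrt{\log L}$. Along that spine the character leans towards some $n^{it}$. The early generations contribute only a scalar factor, and the last few determine the constant.

One therefore expects that $X$ barely changes if the $k$-th generation from the top is perturbed by noise of size $\tau/k^2$. A function with this stability can be approximated using degree polynomial in $k$ in that generation. The primes there are of size about $x^{2^{-k}}$, so the approximation has length $x^{O(1)}$. Characters cannot distinguish such a polynomial from its random counterpart.

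### 2.3 Proofs in the random model

#### 2.3.1 The spine decomposition

Put $R_0=2e/\tan(\pi/4m)$. A **weight** is a completely multiplicative function $\alpha$ with $1\le\alpha(p)\le R_0$ for all $p$, and $\alpha(p)\le1.1$ when $\log p\le\sqrt L$. Weights other than $\alpha=1$ are needed in Section 3. Write
$$\Delta=\sum_{p\le x}\frac{\alpha(p)-1}p,\qquad X_\alpha=x^{-1/2}\sum_{n\le x}\alpha(n)f(n).$$
For $\sqrt L/2\le\ell=\log y\le L$ and $0\le\sigma\le1/\ell$, define
$$F(t)=F_{y,\sigma}(t)=\prod_{p\le y}\big(1-\alpha(p)f(p)p^{-1/2+\sigma-it}\big)^{-1},\qquad Z=\mathbb E|F(0)|^{2q},\qquad\frac{d\mathbb Q}{d\mathbb P}=\frac{|F(0)|^{2q}}Z .$$
Let $\mathcal F_y=\sigma(f(p):p\le y)$ and $\rho(u)=F(u/\ell)/F(0)$.

Given a bounded interval $J$, select the spine $t\in J$ with density $|F(t)|^2/\int_J|F|^2$. The function $f_t(n)=f(n)n^{it}$ has the same law as $f$. Replacing $f$ by $f_t$ therefore gives, for every functional $\Psi\ge0$,
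$$\mathbb E\Psi(f)=\ell Z\int_J\mathbb E^{\mathbb Q}\Big[\frac{\Psi(f_t)}{|F(0)|^{2q}B_t}\Big]dt,\qquad B_t=\int_{\ell(J-t)}|\rho(u)|^2du.\tag{2}$$

**Lemma 5.** *Let $T\ge1$ and $1\le U\le2T\ell$. Suppose $|s|\le U/\ell$, and $|s|\ge U/(2\ell)$ unless $U=1$. Split $F=F^-F^+$ according to whether $\log p\le\ell/U$ or not. For bounded real exponents,*
$$\mathbb E\big[|F^-(0)|^{2a_1}|F^-(s)|^{2a_2}|F^+(0)|^{2b_1}|F^+(s)|^{2b_2}\big]=e^{O_T(1)+O(\Delta)}(\ell/U)^{(a_1+a_2)^2}U^{b_1^2+b_2^2}.$$
*Inserting the indicator that $\log|F(0)|$ lies in a given unit interval multiplies the expectation by $O((\log L)^{-1/2})$.*

The proof is in Appendix A. In particular $Z=e^{O(1+\Delta)}\ell^{q^2}$. The next lemma controls the branches that leave the spine early. Put $\delta=\min(1,q-1)/5$.

**Lemma 6.** *Let $a\in[\delta,q-1+2\delta]$ and $K\ge0$. Let $E$ be the event that $\log|F(0)|$ lies in a given unit interval. There is $c=c(\mathcal Q)>0$ such that*
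$$\mathbb E^{\mathbb Q}\Big[\Big(\int_{K\le|u|\le T\ell}|\rho(u)|^2du\Big)^a\mathbf 1_E\Big]\ll_T\frac{e^{O(\Delta)}(1+K)^{-c}}{\sqrt{\log L}}.$$

*Proof.* Cover the range by the shells $\mathcal D_1=[-1,1]$ and $\mathcal D_U=\{U/2<|u|\le U\}$ for $U=2,4,\dots$. In the following bounds we omit the factor $e^{O_T(1)+O(\Delta)}(\log L)^{-1/2}$.

If $a\ge1$, Lemma 5 bounds $\mathbb E^{\mathbb Q}[|\rho(u)|^{2a}\mathbf 1_E]$ by $U^{-2a(q-a)}$ on $\mathcal D_U$. By Jensen's inequality, the shell contributes at most $U^{a(2a+1-2q)}$.

If $a<1$, put
$$V_1=|F^-(0)|^{2q}|F^+(0)|^{2q-2a},\qquad V_2=\int_{\mathcal D_U}\frac{|F(u/\ell)|^2}{|F^-(0)|^2}du .$$
By Hölder's inequality and Lemma 5, the shell contributes
$$Z^{-1}\mathbb E[V_1V_2^a\mathbf 1_E]\le Z^{-1}\mathbb E[V_1\mathbf 1_E]^{1-a}\,\mathbb E[V_1V_2\mathbf 1_E]^a\ll U^{(q-a)^2-q^2+2a}=U^{a(a+2-2q)}.$$

Our choice of $\delta$ makes the exponent negative in both cases. Sum over $U\ge K$, using Minkowski's inequality for $a\ge1$ and subadditivity for $a<1$. ∎

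For $B>0$ and $\zeta\in\mathbb R$ we have
$$e^{-2q\zeta}B^{-1}\min\{1,(e^{2\zeta}B)^m\}\le e^{-2\delta|\zeta|}\big(B^{q-1-\delta}+B^{q-1+\delta}\big).\tag{3}$$
To see this, bound the minimum by the $(q-\delta)$-th power of $e^{2\zeta}B$ when $\zeta\ge0$, and by its $(q+\delta)$-th power otherwise.

Let $V=\ell^{-1}\int_0^1|F|^2$ and $\zeta=\log(|F(0)|/\ell\lambda)$. Apply (2) with $J=[0,1]$ to the event $\{V>\lambda^2\}$, which becomes $\{e^{2\zeta}B_t>1\}$. Use (3), and sum Lemma 6 over unit intervals for $\zeta$. This gives
$$\mathbb P(V>\lambda^2)\ll e^{O(\Delta)}\frac{\ell Z(\ell\lambda)^{-2q}}{\sqrt{\log L}},\qquad\text{so}\qquad\|V\|_{q,\infty}\ll e^{O(\Delta)}\mathcal N^2.\tag{4}$$

#### 2.3.2 Trimming

For integers $j\ge1$,
$$\Big\|\sum a_nf(n)\Big\|_{2j}^2\le\sum d_j(n)|a_n|^2 .\tag{5}$$
This standard inequality follows by expanding the $j$-th power and using Cauchy–Schwarz and $d_j(ab)\le d_j(a)d_j(b)$. Bounding by an Euler product also gives
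$$\sum_{n\le x}\alpha(n)^4d_m(n)^2\ll xL^{O(1)}.\tag{6}$$
Put $T_0=\exp(L^{1/4})$. The next lemma is proved in Appendix A.

**Lemma 7.** *Let $\sqrt L/2\le\log y'<\log y\le\min(L,\theta\log y')$ and $0\le\sigma\le1/\log y$. Suppose $(1+|t|)\nu(t)\in L^2(\mathbb R)$, and set*
$$S=\frac1{2\pi}\int(F_{y,\sigma}-F_{y',\sigma})(t)\,x^{it}\nu(t)\,dt .$$
*Then, for $1\le j\le m$,*
$$\mathbb E[|S|^{2j}\mid\mathcal F_{y'}]^{1/j}\ll_\theta\frac1{\log y'}\int|F_{y',\sigma}(t)|^2|\nu(t)|^2(1+t^2/T_0^2)\,dt .$$

Call the right side $V'$. Since $m>q$, we have
$$\mathbb P(|S|>\lambda)\ll_\theta\mathbb E\min\{1,(V'/\lambda^2)^m\}\ll\lambda^{-2q}\|V'\|_{q,\infty}^q.$$
Apply (4) on each unit interval, using translation invariance. We obtain
$$\|S\|_*\ll_\theta e^{O(\Delta)}\mathcal N\Big(\sum_{n\in\mathbb Z}\sup_{[n,n+1]}|\nu(t)|^2(1+t^2/T_0^2)\Big)^{1/2}.\tag{7}$$

Let $\nu_0(t)=1/(\frac12+it)$. For $\alpha=1$ and $y=x^{1/\theta}$, define the **trimmed sum**
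$$\widetilde X=\frac1{2\pi}\int_{-T}^T(F_{x,0}-F_{y,0})(t)\,x^{it}\nu_0(t)\,dt .$$

**Proposition 8.**

1. *Every weight satisfies $\|X_\alpha\|_*\le e^{O(1+\Delta)}\mathcal N$.*
2. *For fixed $\theta\ge2$ and $T\ge1$, and large $x$, we have $\|X-\widetilde X\|_*\le(O(e^{-\theta})+O_\theta(T^{-1/2}))\mathcal N$.*

*Proof.* Let $\omega$ be the convolution of $e^{-v/2}\mathbf 1_{v\ge0}$ with $T_0\mathbf 1_{[0,1/T_0]}$, and put
$$X_\alpha^\circ=\sum_n\alpha(n)f(n)n^{-1/2}\omega(L-\log n).$$
The coefficients of $X_\alpha-X_\alpha^\circ$ are supported on $n\le x$ and are $\ll x^{-1/2}\alpha(n)(\mathbf 1_{n>xe^{-1/T_0}}+1/T_0)$. By (5), (6) and Cauchy–Schwarz,
$$\|X_\alpha-X_\alpha^\circ\|_{2m}\ll L^{O(1)}T_0^{-1/4}=o(1).$$

Write $\hat\omega(t)=\int\omega(v)e^{-itv}dv$. For $0\le\sigma\le1/4$,
$$|\hat\omega(t+i\sigma)|^2(1+t^2/T_0^2)\ll(1+t^2)^{-1}.$$

Take $\theta\ge1$ and $y_k=x^{2^{-k}/\theta}$. Let $k_1$ be the first index with $\log y_{k_1}\le\sqrt L$. For $k<k_1$, put $\sigma=1/\log y_k$. The terms of $X_\alpha^\circ$ with $y_{k+1}<P(n)\le y_k$ sum to
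$$\frac{x^{-\sigma}}{2\pi}\int(F_{y_k,\sigma}-F_{y_{k+1},\sigma})(t)\,x^{it}\hat\omega(t+i\sigma)\,dt .$$
By (7), with ratio 2 between the logarithms, this has norm $\ll e^{O(\Delta)}\exp(-2^k\theta)\mathcal N$.

For the terms with $P(n)\le y_{k_1}$, use (5) and $\omega(v)\ll e^{-v/\sqrt L}$. Their $L^{2m}$ norm is $\ll e^{-\sqrt L}L^{O(1)}$.

Hence the part of $X^\circ_\alpha$ with $P(n)\le x^{1/\theta}$ has norm $\ll(e^{O(\Delta)-\theta}+o(1))\mathcal N$. Taking $\theta=1$ proves part 1.

For part 2, apply (7) to the remaining terms with $\nu=\hat\omega-\nu_0\mathbf 1_{[-T,T]}$. This function is $O(T/T_0)$ on $[-T,T]$ and equals $\hat\omega$ elsewhere. ∎

#### 2.3.3 The limiting constant

Put $\lambda=L^{q-1}e^z$, $\mathfrak p=(\mathcal N/\lambda)^{2q}$ and $\kappa=C_q/(2q\sqrt\pi)$. By passing to subsequences, the formula in Theorem 1 is equivalent to
$$\mathfrak p^{-1}\,\mathbb P(|X(h)|>\lambda)\to\kappa e^{-\xi^2}\quad\text{whenever }z/\sqrt{\log L}\to\xi\in[-\infty,\infty].\tag{8}$$

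**Proposition 9.** *The limit in (1) exists and is finite, and (8) holds for $h=f$.*

*Proof.* Fix $\theta$ and $T$, and take $\alpha=1$, $\sigma=0$, $y=x^{1/\theta}$. Let $\Phi:[0,\infty)\to[0,1]$ be Lipschitz, equal to 0 near 0 and to 1 near infinity. By (2) with $J=[-T,T]$,
$$\mathbb E\Phi(|\widetilde X|/\lambda)=\ell Z(\ell\lambda)^{-2q}\int_{-T}^T\mathbb E^{\mathbb Q}[\Xi_t]\,dt,\qquad\Xi_t=\frac{e^{-2q\zeta}\Phi(e^\zeta|Y_t|)}{B_t}.\tag{9}$$
Here $\zeta=\log(|F(0)|/\ell\lambda)$ and
$$Y_t=\frac1{2\pi}\int_{\ell(J-t)}\rho(u)(G(u)-1)e^{i\theta u}\nu_0(t+u/\ell)\,du,\qquad G(u)=\frac{F_{x,0}(u/\ell)}{F_{y,0}(u/\ell)}.$$
Let $Y_t^K$ and $B^K$ be the same integrals as $Y_t$ and $B_t$, restricted to $|u|\le K$. Constants may depend on $\theta$, $T$ and $\Phi$ until the last step.

*Uniform integrability.* The measure $\mathbb Q$ does not change the primes above $y$. Lemma 7 therefore gives $\mathbb E^{\mathbb Q}[|Y_t|^{2m}\mid\mathcal F_y]\ll B_t^m$. So $\mathbb E^{\mathbb Q}[\Xi_t\mid\mathcal F_y]$ is bounded by a constant times (3), with $B=B_t$. By Lemma 6, $\sqrt{\log L}\,\mathbb E^{\mathbb Q}\Xi_t\ll1$ uniformly in $t$.

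When $B\notin[1/D,D]$, we have $B^{q-1\pm\delta}\le D^{-\delta}(B^\delta+B^{q-1+2\delta})$. Thus the region where $|\zeta|>D$ or $B_t\notin[1/D,D]$ contributes $O(D^{-\delta})$ to $\sqrt{\log L}\,\mathbb E^{\mathbb Q}\Xi_t$. After a Lipschitz cutoff of this region, $\Xi_t$ is a bounded Lipschitz function of $(\zeta,Y_t,B_t)$.

*Removing early branches.* Lemma 7 also gives $\mathbb E^{\mathbb Q}[|Y_t-Y_t^K|^2\mid\mathcal F_y]\ll B_t-B^K$. Conditional Jensen and Lemma 6 with $a=\delta$ yield
$$\sqrt{\log L}\;\mathbb E^{\mathbb Q}\big[\mathbf 1_{|\zeta|\le D}\min\{1,|Y_t-Y_t^K|+B_t-B^K\}\big]\ll_DK^{-c}.\tag{10}$$

*The last generations.* Let $|t|<T$, and let $\Psi$ be bounded and Lipschitz, vanishing for large $|\zeta|$. Appendix A proves
$$\sqrt{\pi\log L}\;\mathbb E^{\mathbb Q}\Psi(\zeta,Y_t^K,B^K)\to e^{-\xi^2}\int_{\mathbb R}\mathbb E\Psi(v,\nu_0(t)\mathcal Y^K,\mathcal B^K)\,dv,\tag{11}$$
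and the same statement jointly for two values of $K$.

With $\xi=0$, (10) and (11) show that $(\mathcal Y^K,\mathcal B^K)$ is Cauchy in probability. This defines $\mathcal Y_\theta$ and $\mathcal B\in(0,\infty)$. Now let $K\to\infty$ and then $D\to\infty$. We obtain
$$\sqrt{\pi\log L}\;\mathbb E^{\mathbb Q}\Xi_t\to e^{-\xi^2}|\nu_0(t)|^{2q}\,\mathbb E\frac{|\mathcal Y_\theta|^{2q}}{\mathcal B}\int_0^\infty\Phi(s)s^{-2q-1}ds .$$
The expectation on the right is finite, by the case $\xi=0$ and the uniform bound above.

*Removing the truncations.* By Mertens' theorem, $Z\sim a(q)(e^\gamma\ell)^{q^2}$. Also $\int_{\mathbb R}|\nu_0|^{2q}=2\pi\Gamma(2q-1)/\Gamma(q)^2$. Use dominated convergence in (9), and approximate indicators from above and below by functions $\Phi$. For each $s>0$,
$$\mathfrak p^{-1}\mathbb P(|\widetilde X|>s\lambda)\to\kappa_{\theta,T}\,e^{-\xi^2}s^{-2q}.$$
As $T\to\infty$, $\kappa_{\theta,T}$ tends to the number $\kappa_\theta$ obtained from $\kappa$ by omitting the limit in (1).

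Put $\eta=e^{-\theta/2}$, apply Proposition 8(2) to $\{|X-\widetilde X|>\eta\lambda\}$, and let $T\to\infty$. Every limit point of $\mathfrak p^{-1}\mathbb P(|X|>\lambda)$ then lies between
$$(1+\eta)^{-2q}\kappa_\theta e^{-\xi^2}-O(\eta^{2q})\qquad\text{and}\qquad(1-\eta)^{-2q}\kappa_\theta e^{-\xi^2}+O(\eta^{2q}).$$
These implied constants do not depend on $\theta$. Taking $\xi=0$ and $\theta\to\infty$ shows that $\kappa_\theta$ has a finite limit. Then (8) follows for every $\xi$. ∎

## 3 A short approximation that preserves rare events

### 3.1 Problem formulation

Regard functions of $(f(p))_{p\le x}$ as functions on a torus. For coprime $a$ and $b$, the monomial $f(a)\overline{f(b)}$ has **height** $ab$. A trigonometric polynomial $g$ can be evaluated at $h$. If all its monomials have height at most $H^{1/2j}$, expanding the power gives
$$\mathbb E|g(h)|^{2j}=\mathbb E|g|^{2j}.\tag{12}$$

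To study a tail, we would like to split $X$ according to its size. The pieces are not polynomials, so (12) does not apply to them. We therefore need a linear operator that makes every function short, is nearly contractive on each $L^{2j}$, and nearly fixes $X$. Its error on $X$ must be small when evaluated at $h$, relative to the probability of the rare event.

### 3.2 Description of the approximation and main results

**Proposition 10.** *Suppose $\log H/L\to\infty$. There are linear operators $\mathcal P$ and $\mathcal A$, depending on $x$ and $H$, with the following properties, uniformly for $q\in\mathcal Q$.*

1. *$\mathcal P$ is convolution with a symmetric probability measure, $0\le\mathcal P\le I$ on $L^2$, and $\|X-\mathcal PX\|_*=o(\mathcal N)$.*
2. *For each fixed $j$, $\|\mathcal A-\mathcal P\|_{L^{2j}\to L^{2j}}\to0$. For large $x$, every function in the range of $\mathcal A$ is a polynomial satisfying (12).*
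3. *$\|X(h)-(\mathcal AX)(h)\|_*=o(\mathcal N)$.*

We first deduce the theorems, leaving the positivity of $C_q$ to the end.

*Proof of Theorem 1.* We prove (8). Put $U=X/\lambda$. By Propositions 8 and 9, for every $s>0$,
$$\mathbb P(|U|>s)\ll\mathfrak p\,s^{-2q},\qquad \mathfrak p^{-1}\mathbb P(|U|>s)\to\kappa e^{-\xi^2}s^{-2q}.\tag{13}$$
Define the soft threshold $u_a=U(1-a/|U|)_+$. For fixed $0<a<1<b$, write
$$U=(U-u_a)+v+u_b,\qquad v=u_a-u_b,\qquad|v|=(\min(|U|,b)-a)_+ .$$

*The outer pieces.* By (13), $\mathbb E|U-u_a|^{2m}\ll a^{2m-2q}\mathfrak p$ and $\mathbb E|u_b|^2\ll b^{2-2q}\mathfrak p$. Apply Proposition 10(2) and Markov's inequality to these two pieces, and Proposition 10(3) to the approximation error. For fixed $\eta>0$,
$$\mathbb P\big(|X(h)/\lambda-(\mathcal Av)(h)|>3\eta\big)\ll\big(\eta^{-2m}a^{2m-2q}+\eta^{-2}b^{2-2q}+o(1)\big)\mathfrak p.\tag{14}$$

*Stability of the middle piece.* Obtain $f'$ from $f$ by multiplying by independent noise whose law is the kernel of $\mathcal P$. The pair $(f,f')$ is exchangeable.

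The soft threshold $\psi(w)=w(1-a/|w|)_+$ is the identity minus the projection onto a disc. It therefore satisfies
$$|\psi(w)-\psi(w')|^2\le\operatorname{Re}\big[(\psi(w)-\psi(w'))\overline{(w-w')}\big].$$
Insert $w=U(f)$ and $w'=U(f')$, and take expectations. Since $0\le\mathcal P\le I$,
$$\|u_a-\mathcal Pu_a\|_2^2\le\langle u_a,(I-\mathcal P)u_a\rangle\le\operatorname{Re}\langle u_a,(I-\mathcal P)U\rangle\le\int_a^\infty\mathbb E\big[|U-\mathcal PU|\mathbf 1_{|U|>s}\big]ds .$$
By Proposition 10(1) and (13), the last integral is at most
$$o(\mathfrak p^{1/2q})\int_a^\infty(\mathfrak p s^{-2q})^{1-1/2q}ds=o(\mathfrak p).$$
Here we used $q>1$. The same argument applies to $u_b$.

As $|v|\le b$, it follows that $\|v-\mathcal Pv\|_{2j}^{2j}=o(\mathfrak p)$ for every fixed $j$. Also $\|v\|_{2j}^{2j}\ll_{a,b,j}\mathfrak p$. Proposition 10(2) now gives
$$\mathbb E|(\mathcal Av)(h)|^{2j}=\mathbb E|v|^{2j}+o(\mathfrak p),\qquad j=1,2,\dots\tag{15}$$

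*The method of moments.* Weight the laws of $|v|^2$ and $|(\mathcal Av)(h)|^2$ by $\mathfrak p^{-1}w$, where $w$ denotes the value of the variable. By (13), the first family of finite measures converges, with all its moments. The limit is supported on $[0,(b-a)^2]$ and has no atom in the interior. By (15), the second family has the same limiting moments.

A compactly supported measure is determined by its moments, so the second family converges weakly to the same limit. Integrating $w^{-1}\mathbf 1_{w>s^2}$ gives
$$\mathfrak p^{-1}\mathbb P\big(|(\mathcal Av)(h)|>s\big)\to\kappa e^{-\xi^2}(s+a)^{-2q},\qquad0<s<b-a .$$
Take $s=1\pm3\eta$ and combine this with (14). Letting $a\to0$ and $b\to\infty$, and then $\eta\to0$, proves (8). ∎

*Proof of Theorem 2.* Propositions 8(1) and 10, with Marcinkiewicz interpolation, give $\|X(h)\|_*\ll\mathcal N$ uniformly for $q\in\mathcal Q$. Use this at the two exponents $q\pm(\log L)^{-1/2}$. The identity $(q'-1)^2-2q'(q-1)=(q'-q)^2+1-q^2$ yields
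$$\mathbb P\big(|X(h)|>L^{q-1}e^z\big)\ll\frac{L^{1-q^2}e^{-2qz}}{\sqrt{\log L}}\,e^{-2|z|/\sqrt{\log L}} .$$
Now write
$$\mathbb E|X(h)|^{2q}=L^{2q(q-1)}\int_{\mathbb R}2q\,e^{2qz}\,\mathbb P\big(|X(h)|>L^{q-1}e^z\big)\,dz$$
and substitute $z=\xi\sqrt{\log L}$. Dominated convergence gives $L^{-(q-1)^2}\mathbb E|X(h)|^{2q}\to C_q$.

Harper [8, Theorem 1] proved that $\mathbb E|X(f)|^{2q}\asymp_qL^{(q-1)^2}$ for every fixed real $q\ge1$. Taking $h=f$ shows that $C_q>0$. ∎

### 3.3 Proof of Proposition 10

For a finite set $I$ of primes, let $N$ be the operator multiplying the monomial $\prod f(p)^{e_p}$ by its degree $\sum_{p\in I}|e_p|$. Let $\Pi_j$ be the projection onto degree $j$. For an integer $M\ge m$, let $\Lambda_M$ be the closure of
$$\{\tanh(\zeta/2):|\operatorname{Im}\zeta|\le\pi/2M\}.$$
This is a lens with vertices $\pm1$. The bounds in the next lemma do not depend on $I$.

**Lemma 11.**

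1. *If $w\in\Lambda_M$, then $w^N$ is a contraction on $L^s$ for $2\le s\le2M$.*
2. *The projection $\Pi_j$ has norm at most $\tan(\pi/4m)^{-j}$ on $L^2$ and on $L^{2m}$.*
3. *For $1/2\le w_0<1$ and an integer $n\ge1$, there is a complex measure $\mu$ on $\partial\Lambda_M$ such that*
$$\int w^jd\mu=w_0^j\quad(j\ge n),\qquad\|\mu\|\ll_M(1-w_0)^{-1}\exp\Big(-n\Big(\frac{1-w_0}2\Big)^M\Big).$$

*Proof.* For $|w|\le1$, the operator $w^N$ is a contraction on $L^2$. For real $w\in(-1,1)$, it is convolution with a product of Poisson kernels, and so is a contraction on $L^\infty$.

Apply Stein's interpolation theorem [16] to $w=\tanh(\zeta/2)$ on the strip $0\le\operatorname{Im}\zeta\le\pi/2$. Matrix elements against simple functions are bounded, continuous and analytic inside the strip. We obtain a contraction on $L^{\pi/\operatorname{Im}\zeta}$. Interpolation with $L^2$ and complex conjugation give part 1. The vertices $\pm1$ give isometries.

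The lens $\Lambda_m$ contains the disc of radius $\tan(\pi/4m)$ about 0. Cauchy's formula on its boundary proves part 2.

For part 3, set
$$\varphi(w)=\frac{(1+w)^M-(1-w)^M}{(1+w)^M+(1-w)^M}=\tanh(M\zeta/2).$$
This function has modulus one on $\partial\Lambda_M$ and no poles in $\Lambda_M$. Its only zero there is a simple zero at 0. Take
$$d\mu=\Big(\frac{\varphi(w_0)}{\varphi(w)}\Big)^n\frac{dw}{2\pi i(w-w_0)} .$$
For $j\ge n$, the function $w^j/\varphi(w)^n$ is holomorphic on the lens, so Cauchy's formula gives the stated moments. The bound on $\|\mu\|$ follows from
$$0<\varphi(w_0)\le\exp\big(-((1-w_0)/2)^M\big),\qquad\operatorname{dist}(w_0,\partial\Lambda_M)\gg_M1-w_0 .\qquad∎$$

*Proof of Proposition 10.* Let $k_0=\lfloor\frac12\log_2L\rfloor$. Partition the primes up to $x$ into generations
$$I_k=\{p:2^{-k}L<\log p\le2^{1-k}L\}\quad(1\le k<k_0),\qquad I_{k_0}=\{p:\log p\le2^{1-k_0}L\}.$$
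Denote their degree operators and projections by $N_k$ and $\Pi_{k,j}$.

*Construction.* Put $\tau=1/M$ and $w_k=e^{-\tau/k^2}$. Let $\mu_k$ be given by Lemma 11(3) with $w_0=w_k$ and $n=n_k=c_Mk^{2M+2}$. For a sufficiently large integer $c_M$,
$$\|\mu_k\|\le\tau e^{-k^2}\quad\text{for all }k.$$
Define
$$\mathcal P=\prod_kw_k^{N_k},\qquad\mathcal A_k=w_k^{N_k}-\int w^{N_k}d\mu_k(w),\qquad\mathcal A=\prod_k\mathcal A_k .$$
All these operators commute. By Lemma 11(1), on $L^s$ with $2\le s\le2M$ we have $\|\mathcal A-\mathcal P\|\ll\tau$. Any product of distinct $\mathcal A_k$ has norm at most 2 on these spaces.

The operator $\mathcal A_k$ annihilates all degrees $N_k\ge n_k$. Put $c_M'=2+2\sum_kn_k2^{-k}<\infty$. The range of $\mathcal A$ then consists of polynomials of height at most $x^{c_M'}$.

Choose $M\to\infty$ so slowly that $x^{2Mc_M'}\le H$. This proves part 2. No implied constant in the rest of the proof depends on $M$.

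*Stability of $X$.* For complex $\zeta$, put $X_{[\zeta]}=\prod_ke^{\zeta N_k/k^2}X$. Then $X_{[1]}=X_\alpha$ for the weight $\alpha(p)=e^{1/k^2}$, $p\in I_k$. This weight has
$$\Delta\ll\sum_kk^{-2}+k_0^{-2}\log L\ll1.$$
So $\|X_{[1]}\|_*\ll\mathcal N$ by Proposition 8(1).

The polynomial $X$ contains no conjugates. Hence, for $|\zeta|\le1$, $X_{[\zeta]}$ is obtained from $X_{[1]}$ by a rotation of the variables and a Poisson convolution. Thus $\|X_{[\zeta]}\|_*\ll\mathcal N$ on the unit disc. Cauchy's formula at $\zeta=\mp\tau$ gives
$$\|\mathcal PX-X\|_*+\|\mathcal P^{-1}X-X\|_*\ll\tau\mathcal N.\tag{16}$$
This proves part 1.

By (12) and Marcinkiewicz interpolation, the map $g\mapsto(\mathcal Ag)(h)$ is bounded for $\|\cdot\|_*$. In view of (16), part 3 will follow from
$$\big\|(X-\mathcal A\mathcal P^{-1}X)(h)\big\|_*\ll\tau\mathcal N.\tag{17}$$

*The discarded terms.* Put $e_k(j)=w_k^{-j}\int w^jd\mu_k$. Then
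$$|e_k(j)|\le\tau e^{-k^2}e^{j/k^2},\qquad\mathcal A_kw_k^{-N_k}=1-e_k(N_k).$$
Expanding the identity $1=e_k+(1-e_k)$ in each generation gives
$$X-\mathcal A\mathcal P^{-1}X=e_{k_0}(N_{k_0})X+\sum_{\emptyset\ne\mathcal K\subset\{1,\dots,k_0-1\}}\ \prod_{k\in\mathcal K}e_k(N_k)\prod_{k\le k_0,\ k\notin\mathcal K}(1-e_k(N_k))\,X .$$

The first term has height at most $x$. By (12), (5) and (6), its value at $h$ has $L^{2m}$ norm $\ll\tau e^{-k_0^2}L^{O(1)}\ll\tau$.

For a given $\mathcal K$, let $\alpha$ equal $R_0$ on the generations in $\mathcal K$ and $1/w_k$ on each other generation $I_k$. This is a weight with $\Delta\ll1+|\mathcal K|$. By Proposition 8(1), $\|X_\alpha\|_*\le C^{1+|\mathcal K|}\mathcal N$ for some $C=C(\mathcal Q,m)$.

Decompose by the exact degrees $\mathbf j=(j_k)_{k\in\mathcal K}$. The $\mathcal K$-term equals
$$\sum_{\mathbf j}\Big(\prod_{k\in\mathcal K}e_k(j_k)R_0^{-j_k}\Big)\mathcal A_{\mathbf j}X_\alpha,\qquad\mathcal A_{\mathbf j}=\prod_{k\in\mathcal K}\Pi_{k,j_k}\prod_{k\notin\mathcal K}\mathcal A_k .$$
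Since $X_\alpha$ is supported on $n\le x$, a summand vanishes unless $\sum_{k\in\mathcal K}j_k2^{-k}\le1$. For the remaining $\mathbf j$, the entire range of $\mathcal A_{\mathbf j}$ has height at most $x^{c_M'}$.

Therefore (12), Lemma 11(2) and Marcinkiewicz interpolation give
$$\|(\mathcal A_{\mathbf j}X_\alpha)(h)\|_*\ll C^{|\mathcal K|}\mathcal N\prod_{k\in\mathcal K}\tan(\pi/4m)^{-j_k}.$$
By the definition of $R_0$,
$$|e_k(j)|\,R_0^{-j}\tan(\pi/4m)^{-j}\le\tau e^{-k^2}2^{-j}.$$
Summing over $\mathbf j$ and $\mathcal K$ bounds the total by a constant times
$$\mathcal N\Big(\prod_k\big(1+2C\tau e^{-k^2}\big)-1\Big)\ll\tau\mathcal N .$$
This proves (17). ∎

## 4 Conclusions

We have obtained exact tail and real-moment asymptotics for character and zeta sums of length $r^{o(1)}$. The trimmed spine decomposition determines the constant and shows that the sum tolerates summable perturbations of its generations. That stability lets orthogonality detect an event whose probability is a negative power of $\log x$.

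For $x=r^c$ with $c$ fixed and small, our method gives a small relative error but no limit. The asymptotics at such lengths, and the moments of theta functions corresponding to $x\approx\sqrt r$, are not settled here.

## Appendix A. Deferred proofs

*Proof of Lemma 5.* For large $x$, we have $\alpha(p)p^{-1/2+\sigma}\le0.8$ for all $p\le y$. Suppose the factor at $p$ carries exponents $2a$ at $0$ and $2b$ at $s$. Taylor expansion shows that the logarithm of its expectation is
$$\alpha(p)^2p^{-1+2\sigma}\big(a^2+b^2+2ab\cos(s\log p)\big)+O(p^{-3/2}).$$
Replacing $\alpha(p)^2p^{2\sigma}$ by 1 changes the sum over $p$ by $O(1+\Delta)$.

For $\log p\le\ell/U$, replacing the cosine by 1 costs $O(1)$. On the remaining primes, the prime number theorem and partial summation give $\sum\cos(s\log p)/p=O_T(1)$. Mertens' estimate now proves the first assertion.

For the second, tilt $\mathbb P$ by the integrand. The $f(p)$ remain independent, with densities bounded below by a positive constant. The summands $-\log|1-\alpha(p)f(p)p^{-1/2+\sigma}|$ of $\log|F(0)|$ are uniformly bounded and have variances $\gg1/p$. Their total variance is $\gg\log L$. The Berry–Esseen theorem bounds the probability of any unit interval by $O((\log L)^{-1/2})$. ∎

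*Proof of Lemma 7.* Put $\phi(v)=\frac1{2\pi}\int F_{y',\sigma}(t)e^{itv}\nu(t)\,dt$. This function is $\mathcal F_{y'}$-measurable, and
$$S=\sum_{l>1}\alpha(l)f(l)l^{-1/2+\sigma}\phi(L-\log l),$$
where $l$ is composed of primes in $(y',y]$. Apply (5) conditionally, and write $l=pl'$ with $p$ a prime factor of $l$. Then
$$\mathbb E[|S|^{2j}\mid\mathcal F_{y'}]^{1/j}\ll\sum_{l'}\frac{d_j(l')\alpha(l')^2}{l'^{\,1-2\sigma}}\sum_{y'<p\le y}\frac{|\phi(L-\log l'-\log p)|^2}p .$$

Partition the values of $\log p$ into intervals of length $1/T_0$. Since $T_0\le\sqrt{y'}$, the Brun–Titchmarsh inequality gives $\sum1/p\ll1/(T_0\log y')$ on each interval. On any interval $J$ of that length,
$$\sup_J|\phi|^2\ll T_0\int_J|\phi|^2+T_0^{-1}\int_J|\phi'|^2.$$
The inner sum is therefore $\ll(\|\phi\|_2^2+T_0^{-2}\|\phi'\|_2^2)/\log y'$. The outer sum is an Euler product over $(y',y]$ of size $O_\theta(1)$. Plancherel's theorem finishes the proof. ∎

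*Proof of (11).* Under $\mathbb Q$ the $f(p)$ are independent. For $p\le y$,
$$\mathbb E^{\mathbb Q}f(p)=qp^{-1/2}+O(1/p),\qquad\mathbb E^{\mathbb Q}f(p)^2=O(p^{-1/2}).$$
For $p>y$ they are uniform. Split the primes up to $y$ at $\log p=L/(\log L)^2$. Write $\rho=\rho_1\rho_2$ and $\log|F(0)|=S_1+S_2$ accordingly, with index 1 for the smaller primes.

The contribution of $p$ to $(\log\rho)'(u)$ has mean $O(\log p/(\ell p))$ and variance $O((\log p)^2/(\ell^2p))$. Since $\rho_1(0)=1$, integration gives
$$\mathbb E^{\mathbb Q}\sup_{|u|\le K}|\log\rho_1(u)|^2\ll_{K,\theta}(\log L)^{-4}.\tag{18}$$

The same derivative estimate, together with the bounded variance of $\log G(0)$, makes $(\log\rho_2,\log G)$ tight in $C[-K,K]^2$. Prime powers are negligible in these two processes. By Mertens' estimate, the means and covariances of their prime terms converge to those of $(\log\mathcal R,\log\mathcal G)$. Lyapunov's central limit theorem therefore gives $(\rho_2,G)\Rightarrow(\mathcal R,\mathcal G)$. Moreover, $S_2$ has mean and variance $O(\log\log L)$.

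Let $s=\sum1/p$ over the smaller primes, so that $s=\log L+O(\log\log L)$. For $w$ in any fixed bounded interval, the contribution of $p$ to $\mathbb E^{\mathbb Q}e^{iwS_1}$ is
$$1+(iqw-w^2/4)/p+O(|w|p^{-3/2}).$$
Hence the characteristic function of $S_1-qs$ is $O(e^{-w^2s/4})$ on that interval. At $w/\sqrt s$ it converges to $e^{-w^2/4}$. Fourier inversion gives
$$\sqrt{\pi s}\;\mathbb E^{\mathbb Q}\phi(S_1-qs-z')=e^{-z'^2/s}\int\phi+o(1),\tag{19}$$
uniformly in $z'\in\mathbb R$, for integrable $\phi$ with compactly supported Fourier transform.

Approximation from above and below by such functions extends (19) to continuous $\phi$ of compact support. By Arzelà–Ascoli, it holds uniformly over functions with a given compact support and a given Lipschitz bound.

We may now replace $\rho$ by $\rho_2$ on the left side of (11). By (18), the event $\sup_{|u|\le K}|\rho_1-1|>\eta$ has probability $o((\log L)^{-1/2})$. Off that event, $(Y_t^K,B^K)$ changes by at most $\eta\Theta$, where $\Theta$ is a tight function of $(\rho_2,G)$. Conditioning on the larger primes and using (19) bounds the normalized error by $O(\mathbb E^{\mathbb Q}\min(1,\eta\Theta))+o(1)$. This vanishes as $x\to\infty$ and then $\eta\to0$.

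Finally, condition on the larger primes once more. We have $\zeta=S_1-qs-z'$, where $z'$ depends only on those primes and $(z'-z)/\sqrt{\log L}\to0$ in probability. Apply (19), the convergence of $(\rho_2,G)$, and the uniform convergence $\nu_0(t+u/\ell)\to\nu_0(t)$ on $[-K,K]$. This proves (11). The same argument applies jointly to any finite set of values of $K$. ∎
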